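\documentclass[11pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}

\title{Power maps and Galois conjugates of modular symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Predictions for the vanishing of twisted $L$-functions of elliptic curves treat the Galois conjugates of a central value as independent. We prove a second moment form of this hypothesis for the characters of a single large prime modulus $p$. The modular symbols at $x/p$ and $x^k/p$ are asymptotically uncorrelated, and so are the algebraic parts of the central values at $\chi$ and $\chi^k$. The main tool is a power-saving expansion theorem for the map $x\mapsto x^k$ on unions of intervals of length $p^\varepsilon$ in $\F_p$. Its known analogue for $x\mapsto1/x$ rests on expansion in $\mathrm{SL}_2(\F_p)$, which is not available for other exponents.
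\end{abstract}
\maketitle

\section{Introduction}

Let $f(z)=\sum_{n\ge1}a_f(n)e(nz)$ be a cusp form of weight $2$ for $\Gamma_0(q)$. Its modular symbols are the periods
\[
\langle r\rangle_f=2\pi i\int_{i\infty}^rf(z)\,dz,\qquad r\in\Q/\Z .
\]
For a prime $p\nmid q$ and a character $\chi$ modulo $p$ put
\[
\Lambda_f(\chi)=\sum_{x\in\F_p^\times}\chi(x)\langle x/p\rangle_f .
\]
If $\chi\neq1$, the Birch--Stevens formula says that $\Lambda_f(\chi)=\tau(\chi)L(f,\bar\chi,1)$.

Mazur, Rubin and Stein proposed to study the vanishing of these central values through the statistics of modular symbols, see \cite{MR}. Petridis and Risager \cite{PR} proved their conjectures on the mean, the variance and the Gaussian law with an average over the denominator. For a single prime denominator the variance was found in \cite{BFKMMS}. In particular, for a newform $f$,
\begin{equation}\label{variance}
\frac1p\sum_{x\in\F_p^\times}\abs{\langle x/p\rangle_f}^2
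=\frac1{p-1}\sum_{\chi\bmod p}\frac{\abs{\Lambda_f(\chi)}^2}{p}\asymp\log p .
\end{equation}
Kim and Lee \cite{KL} have now proved the Gaussian law for individual denominators.

The predictions on vanishing need a further assumption, which these results do not touch. Suppose that $f$ belongs to an elliptic curve over $\Q$. After division by a real or imaginary period, $\Lambda_f(\chi)$ lies in $\Q(\chi)$. Its Galois conjugates come from the numbers $\Lambda_f(\chi^k)$ with $k$ prime to the order of $\chi$, so these numbers vanish together. David, Fearnley and Kisilevsky \cite{DFK} model the conjugates, up to complex conjugation, as independent random variables. This is why they expect only finitely many vanishing twists of each prime order $\ge7$.

On the side of modular symbols, the map $\chi\mapsto\chi^k$ corresponds to raising the numerator to the $k$th power. We prove that this operation destroys all correlation.

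\begin{theorem}\label{thm-symbols}
Let $f,g\in S_2(\Gamma_0(q))$, and let $a,b$ be non-zero integers with $\abs a\ne\abs b$. As the prime $p$ tends to infinity,
\[
\frac1p\sum_{u\in\F_p^\times}\psi(u)\,\langle c_1u^a/p\rangle_f\,\overline{\langle c_2u^b/p\rangle_g}
\ll_{f,g,a,b}(\log p)^{3/4}(\log\log p)^{1/2},
\]
uniformly in $c_1,c_2\in\F_p^\times$ and in the character $\psi$ modulo $p$.
\end{theorem}

\begin{theorem}\label{thm-values}
Under the same hypotheses, and uniformly in $c\in\F_p^\times$ and $\psi$,
\[
\frac1{p-1}\sum_{\chi\bmod p}\chi(c)\,\frac{\Lambda_f(\psi\chi^a)\overline{\Lambda_g(\chi^b)}}{p}
\ll_{f,g,a,b}(\log p)^{3/4}(\log\log p)^{1/2}.
\]
\end{theorem}

By \eqref{variance}, the correlation coefficient of $\Lambda_f(\chi^a)$ and $\Lambda_f(\chi^b)$ is therefore $O((\log p)^{-1/4+\varepsilon})$ for a newform $f$. The hypothesis $\abs a\neq\abs b$ is necessary, by \eqref{variance} and the functional equation.

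Both theorems come from an estimate in which modular forms play no role. For functions on $\F_p$ write $\norm F^2=\sum_x\abs{F(x)}^2$. For $2<Z\le p$ let
\[
\cS(Z)=\operatorname{span}\{x\mapsto e(nx/p):0<\abs n\le p/Z\}.
\]
These functions have mean zero and vary slowly on intervals much shorter than $Z$. Put
\[
\cL=1\ \text{ if } ab>0,\qquad \cL=\log\log p\ \text{ if }ab<0 .
\]

\begin{theorem}\label{thm-general}
Let $a,b$ be non-zero integers with $\abs a\ne\abs b$. There is $\delta=\delta(a,b)>0$ such that, for all odd primes $p$, all $2<Z\le p$ and all $F,G\in\cS(Z)$,
\[
\sum_{u\in\F_p^\times}\psi(u)F(c_1u^a)\overline{G(c_2u^b)}
\ll_{a,b}\exp\Big(-\delta\frac{(\log Z)^2}{\cL\log p}\Big)\norm F\norm G,
\]
uniformly in $c_1,c_2\in\F_p^\times$ and in the character $\psi$.
\end{theorem}

Weil's bound gives the factor $p^{1/2}/Z$ here, which is useful only for $Z>p^{1/2}$. When $ab>0$, Theorem \ref{thm-general} saves $p^{\delta\varepsilon^2}$ at $Z=p^\varepsilon$, and it remains non-trivial down to $Z=\exp(C\sqrt{\log p})$. It has the following form for sets.

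\begin{theorem}\label{thm-sets}
Let $k\ge2$. There is $\delta=\delta(k)>0$ with the following property. If $A,B\subseteq\F_p$ are unions of intervals of length at least $H$, where $1\le H\le p$, then
\[
\#\{x\in A:x^k\in B\}=\frac{\abs A\abs B}p
+O_k\Big(\exp\Big(-\delta\frac{(\log H)^2}{\log p}\Big)\sqrt{\abs A\abs B}\Big).
\]
\end{theorem}

\begin{remark}
These results fall short of the conjectures on vanishing in \cite{DFK,MR}, and they give no new bound for the number of vanishing twists. We prove that the conjugates are uncorrelated, not that they are independent. We obtain independence only pairwise, for the two halves into which each symbol splits, see Proposition \ref{prop-halves}. The modulus has to be prime, and the Gauss sums in $\Lambda_f$ and $\Lambda_g$ are needed for our proof of Theorem \ref{thm-values}.
\end{remark}

\begin{remark}
The closest earlier work concerns the exponent $k=-1$. In that case Shkredov \cite{Sh} proved a power-saving analogue of Theorem \ref{thm-sets} by the method of Bourgain and Gamburd \cite{BG}. Versions for general moduli, based on \cite{Zh}, are the arithmetic input of \cite{KL}. These arguments use that translations and inversion lie in $\mathrm{PGL}_2(\F_p)$.

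Averages over the pairs $(\chi^a,\chi^b)$ were introduced by Fouvry, Kowalski and Michel \cite{FKM}, who evaluated them for Dirichlet $L$-functions. There the two Dirichlet polynomials have length about $p^{1/2}$, while ours have length about $p$. Qualitative equidistribution of rational points with monomial numerators on horocycles was proved by Einsiedler, Luethi and Shah \cite{ELS}, using invariance under multiplication by small primes.
\end{remark}

\begin{remark}
We follow the principle of Sarnak and Xue \cite{SX}, which compares an upper bound for a trace with a lower bound for a multiplicity. Our trace counts fixed points of words in translations, powers and roots. Over the real numbers, the group generated by a translation and an odd prime power is free by a theorem of White \cite{Wh}, which Cohen \cite{Co} extended. We need only that most words are non-trivial, but we need it in characteristic $p$ and for long words, and we prove it with logarithmic differentials. The multiplicity comes from the homogeneity of monomials, through dilations by small integers.
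\end{remark}

\begin{remark}
Section \ref{sec-paths} bounds the number of closed paths. Section \ref{sec-bilinear} proves Theorem \ref{thm-general}, and Section \ref{sec-distribution} deduces Theorem \ref{thm-sets}. In Section \ref{sec-hecke} we return to modular symbols and prove Theorems \ref{thm-symbols} and \ref{thm-values}.
\end{remark}

\section{Closed paths}\label{sec-paths}

In this section $p>a>\abs b\ge1$ and $m\ge2$. For $r,s\in\F_p^m$ let $Y(r,s)$ be the set of $(u_1,v_1,\dots,u_m,v_m)\in(\overline{\F}_p^{\times})^{2m}$ such that
\begin{equation}\label{cycle}
v_j^b=u_j^b+s_j,\qquad u_{j+1}^a=v_j^a+r_j\qquad(j\in\Z/m\Z).
\end{equation}
Let $N(r,s)$ be the number of its points with coordinates in $\F_p$. Each coordinate leaves at most $a$ choices for the next, so that
\begin{equation}\label{crude}
N(r,s)\le p\,a^{2m}.
\end{equation}
After clearing denominators, the $2m$ equations have degree at most $2a$. B\'ezout's inequality for isolated solutions gives
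\begin{equation}\label{bezout}
N(r,s)\le(2a)^{2m}\qquad\text{if $Y(r,s)$ is finite.}
\end{equation}
We shall show that $Y(r,s)$ is very rarely infinite.

\subsection{Curves of closed paths}
Suppose that $Y(r,s)$ contains an irreducible curve. Let $K$ be its function field over $\overline\F_p$, and view $u_j,v_j$ as generators of $K$. By \eqref{cycle} each of them is algebraic over the field generated by any other, so all are non-constant.

\begin{lem}\label{lem-place}
Suppose that $s_j\ne0$, and let $\fp$ be a place of $K$ at which $u_j$ vanishes. Then for some $i\ne j$ one of $u_i,v_i$ has a zero or a pole at $\fp$.
\end{lem}

\begin{proof}
Write $Dw=dw/w$. Since $p\nmid ab$, differentiating \eqref{cycle} gives
\begin{equation}\label{dlog}
v_i^b\,Dv_i=u_i^b\,Du_i,\qquad u_{i+1}^a\,Du_{i+1}=v_i^a\,Dv_i .
\end{equation}
The $Du_i$ and $Dv_i$ span the one-dimensional space of differentials of $K$. By \eqref{dlog}, none of them is zero. Multiplying the relations around the cycle, we find $\prod_i(u_i/v_i)^{b-a}=1$. Hence $\prod_iu_i/v_i$ is constant, and
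\begin{equation}\label{sumzero}
\sum_i(Dv_i-Du_i)=0 .
\end{equation}

Assume that $u_i$ and $v_i$ are units in the valuation ring $\mathcal O_\fp$ for all $i\ne j$. Start from $Dv_{j-1}=v_{j-1}^{-a}u_j^aDu_j$ and use \eqref{dlog} backwards around the cycle. This shows that $Du_i,Dv_i\in\mathcal O_\fp\,u_j^aDu_j$ for all $i\ne j$. The remaining term of \eqref{sumzero} is
\[
Dv_j-Du_j=-s_jv_j^{-b}Du_j .
\]
Therefore $v_j^{-b}\in u_j^a\mathcal O_\fp$. With $e=\operatorname{ord}_\fp u_j>0$, this means that $\operatorname{ord}_\fp v_j^b\le-ae$. But $v_j^b=u_j^b+s_j$ has order at least $-\abs be$. This contradicts $a>\abs b$.
\end{proof}

\subsection{The average number of closed paths}

\begin{prop}\label{prop-count}
Let $r_1,s_1,\dots,r_m,s_m$ be independent random variables in $\F_p$, each taking any given value with probability at most $1/J$. If
\begin{equation}\label{conditions}
J\ge(2a)^{6m}\quad\text{and}\quad J^{m/4}\ge p,
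\end{equation}
then $\mathbb E\,N(r,s)\le(4a)^{2m}$.
\end{prop}

\begin{proof}
Put $M=(2a)^{3m}$, and call $(s_j,r_j)$ the $j$th pair. We construct events $\mathcal A_j,\mathcal B_j$, for $1\le j\le m$, with the following properties.
\begin{enumerate}
\item[(i)] $\mathcal A_j$ depends only on the pairs $j,\dots,m$. Given the pairs $j+1,\dots,m$, it has probability at most $M/J$.
\item[(ii)] $\mathcal B_1$ is empty. For $j\ge2$, $\mathcal B_j$ depends only on the pairs $1,\dots,j-1$. Given the pairs $1,\dots,j-2$, it has probability at most $M/J$.
\item[(iii)] If $Y(r,s)$ is infinite, then $\mathcal A_j\cup\mathcal B_j$ occurs for every $j$.
\end{enumerate}

Rename $(u_1,v_1,\dots,u_m,v_m)$ as $(w_1,\dots,w_{2m})$, and $(s_1,r_1,\dots,s_m,r_m)$ as $(h_1,\dots,h_{2m})$. Then \eqref{cycle} reads
\begin{equation}\label{links}
w_{l+1}^{e_l}=w_l^{e_l}+h_l,\qquad e_l\in\{a,b\}.
\end{equation}
Suppose that $Y(r,s)$ contains a curve, and fix $j$. We include the event $s_j=0$ in $\mathcal A_j$. If $s_j\neq0$, choose a zero $\fp$ of $u_j$. By Lemma \ref{lem-place}, one of two cases holds.

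\emph{Case 1: some $w_l$ with $l\le2j-2$ is not a unit at $\fp$.} Take the largest such $l$. The function $v_{j-1}^a=u_j^a-r_{j-1}$ is regular at $\fp$, and
\[
r_{j-1}=-v_{j-1}(\fp)^a .
\]
If $l=2j-2$, then $v_{j-1}(\fp)=0$. Otherwise $w_{l+1}$ is a unit, so $w_l^{e_l}$ is regular by \eqref{links}. As it is not a unit, it vanishes at $\fp$. Thus $w_{l+1}(\fp)^{e_l}=h_l$. Following \eqref{links} forwards, we have at most $a$ choices for each of $w_{l+1}(\fp),\dots,w_{2j-2}(\fp)$. Allowing for all $l$, we see that $r_{j-1}$ lies in a set of at most $2m\,a^{2m}\le M$ elements determined by $h_1,\dots,h_{2j-3}$. Let $\mathcal B_j$ be the event that it lies in this set.

\emph{Case 2: some $w_l$ with $l\ge2j+1$ is not a unit at $\fp$.} Take the smallest such $l$. If $b>0$, then $v_j(\fp)^b=s_j$. If $b<0$, then $v_j(\fp)=0$. In both cases $v_j$ and $u_{j+1}$ are regular at $\fp$, and
\begin{equation}\label{next}
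u_{j+1}(\fp)^a=v_j(\fp)^a+r_j .
\end{equation}
If $l=2j+1$, then $u_{j+1}(\fp)=0$. Otherwise $w_l^{e_{l-1}}$ vanishes at $\fp$, as in Case 1, and we follow \eqref{links} backwards. Hence $u_{j+1}(\fp)$ lies in a set of at most $2m\,a^{2m}$ elements determined by the pairs $j+1,\dots,m$. If $b<0$, each element of this set determines $r_j$ by \eqref{next}. If $b>0$, each element together with $r_j$ leaves at most $a$ values for $s_j$. We include these possibilities in $\mathcal A_j$. Its conditional probability is then at most $(2m\,a^{2m+1}+1)/J\le M/J$.

This proves (i)--(iii). If $Y(r,s)$ is infinite, then at least $m/2$ of the $\mathcal A_j$ occur, or at least $m/2$ of the $\mathcal B_j$. Fix a set $I$ of indices. Revealing the pairs in decreasing order, we see that $\bigcap_{j\in I}\mathcal A_j$ has probability at most $(M/J)^{\abs I}$. Revealing them in increasing order gives the same bound for $\bigcap_{j\in I}\mathcal B_j$. By \eqref{conditions},
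\[
\mathbb P\big(Y(r,s)\text{ is infinite}\big)\le2^{m+1}(M/J)^{m/2}\le2^{m+1}J^{-m/4}\le2^{m+1}/p .
\]
Now \eqref{crude} and \eqref{bezout} give $\mathbb E\,N(r,s)\le(2a)^{2m}(1+2^{m+1})\le(4a)^{2m}$.
\end{proof}

\section{The bilinear form}\label{sec-bilinear}

We prove Theorem \ref{thm-general}. Denote its left-hand side by $B(F,G)$. By exchanging $F$ and $G$ and substituting $u\mapsto1/u$ if necessary, we may assume that $a>\abs b$. For arbitrary functions $F,G$ on $\F_p$, Cauchy--Schwarz gives
\begin{equation}\label{trivial}
\abs{B(F,G)}\le\abs{ab}^{1/2}\norm F\norm G .
\end{equation}
So we may also assume that $p$ is large and that
\begin{equation}\label{Zlarge}
(\log Z)^2\ge C_0\log p,
\end{equation}
where $C_0$ is a large constant depending on $a$.

Let $\kappa$ be the maximum of $\abs{B(F,G)}$ over unit vectors $F,G\in\cS(Z)$. For $\lambda\in\F_p^\times$ let $\Pi_\lambda$ be the orthogonal projection onto the span of the functions $e(\lambda nx/p)$ with $\abs n\le p/\sqrt Z$.

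\subsection{Multiplicity}

\begin{lem}\label{lem-mult}
There are $\lambda\in\F_p^\times$, a finite set $\cT$ with $\log\abs\cT\gg_a(\log Z)/\cL$, and functions $F_t,G_t$ of norm at most $1$ for $t\in\cT$, such that the $F_t$ are pairwise orthogonal and
\[
\Pi_1F_t=F_t,\qquad\Pi_\lambda G_t=G_t,\qquad\abs{B(F_t,G_t)}\ge\kappa/2 .
\]
\end{lem}

\begin{proof}
Put $T=Z^{1/(2a)}$ and $L=\lceil8\log p\rceil$. We choose disjoint sets of primes $\cP_1,\dots,\cP_L$ as follows. If $b>0$, we divide the primes up to $T$ into $L$ sets of size at least $T^{1/2}$, which is possible by \eqref{Zlarge}. If $b<0$, we put $\omega=\lfloor\log T/(3\log\log p)\rfloor$ and divide the first $\omega L$ primes into $L$ sets of size $\omega$. These primes are at most $(\log p)^3$, so the product of the primes in each set is at most $T$.

Take unit vectors $F_0,G\in\cS(Z)$ with $\abs{B(F_0,G)}=\kappa$. An integer $n$ with $0<\abs n\le p$ has at most $2\log p$ prime factors. Hence there is a set $\cP=\cP_i$ such that the frequencies $n$ with a prime factor in $\cP$ carry at most a quarter of $\norm{F_0}^2$. Remove these frequencies from $F_0$, and call the result $F$. Since $F_0-F$ lies in $\cS(Z)$ and has norm at most $1/2$, we have $\abs{B(F,G)}\ge\kappa/2$.

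If $b>0$, let $\cT=\cP$ and $\lambda=1$. If $b<0$, let $Q$ be the product of the primes in $\cP$, let $\cT$ be the set of the $2^\omega$ divisors of $Q$, and let $\lambda=Q^b\in\F_p^\times$. In both cases $\cT$ has the required size. Put
\[
F_t(x)=F(t^ax),\qquad G_t(x)=G(t^bx).
\]
The substitution $u\mapsto u/t$ gives $B(F_t,G_t)=\bar\psi(t)B(F,G)$.

The frequencies of $F_t$ are integers $t^an$, where $n$ is non-zero and has no prime factor in $\cP$. They have absolute value at most $p/\sqrt Z<p/2$, and each of them determines $t$. So the $F_t$ are orthogonal and $\Pi_1F_t=F_t$. The frequencies of $G_t$ are $t^bn$ if $b>0$ and $\lambda(Q/t)^{\abs b}n$ if $b<0$, where $\abs n\le p/Z$. So $\Pi_\lambda G_t=G_t$.
\end{proof}

\subsection{The trace}
Define $R_1,R_2:\ell^2(\F_p)\to\ell^2(\F_p^\times)$ by
\[
R_1F(u)=F(c_1u^a),\qquad R_2G(u)=G(c_2u^b).
\]
Then $B(F,G)=\langle VF,G\rangle$ with $V=R_2^*\psi R_1$, where $\psi$ acts by multiplication. Put $X=\Pi_\lambda V\Pi_1$, and let
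\[
J=\lfloor\sqrt Z/4\rfloor,\qquad m=\lceil4\log p/\log J\rceil .
\]
Then $2\le m\ll\log p/\log Z$, and \eqref{conditions} follows from \eqref{Zlarge} if $C_0$ is large enough.

\begin{lem}\label{lem-trace}
We have $\tr\,(X^*X)^m\le(8a)^{2m}$.
\end{lem}

\begin{proof}
For $\mu\in\F_p^\times$ let
\[
P_\mu F(x)=\frac1{J^2}\sum_{1\le h,h'\le J}F\big(x+\mu^{-1}(h-h')\big).
\]
This positive semi-definite operator multiplies $e(\mu nx/p)$ by $\abs{J^{-1}\sum_{h=1}^Je(nh/p)}^2$. If $\abs n\le p/\sqrt Z$, the terms of this sum lie on an arc of length at most $\pi/2$, so the multiplier is at least $1/2$. We can therefore write
\[
X=D_2\widetilde XD_1,\qquad\widetilde X=P_\lambda^{1/2}VP_1^{1/2},\qquad\norm{D_1},\norm{D_2}\le\sqrt2 .
\]
It follows that
\[
\tr\,(X^*X)^m\le2^{2m}\tr\,(\widetilde X^*\widetilde X)^m=2^{2m}\tr\,(K_1\bar\psi K_2\psi)^m,
\]
where $K_1=R_1P_1R_1^*$ and $K_2=R_2P_\lambda R_2^*$.

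Let $h,h'$ be independent and uniform in $\{1,\dots,J\}$. The entries of $K_1$ and $K_2$ are the probabilities
\[
K_1(v,u)=\mathbb P\Big(u^a=v^a+\frac{h-h'}{c_1}\Big),\qquad
K_2(u,v)=\mathbb P\Big(v^b=u^b+\frac{h-h'}{\lambda c_2}\Big).
\]
We expand the trace and bound $\psi$ by $1$. This gives
\[
\abs{\tr\,(K_1\bar\psi K_2\psi)^m}\le\sum_{u_1,v_1,\dots,u_m,v_m}\ \prod_{j\in\Z/m\Z}K_2(u_j,v_j)K_1(v_j,u_{j+1})=\mathbb E\,N(r,s).
\]
Here the $r_j$ and $s_j$ are independent, and are distributed like $(h-h')/c_1$ and $(h-h')/(\lambda c_2)$ respectively. They take each value with probability at most $1/J$, so Proposition \ref{prop-count} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Let $E_t=F_t/\norm{F_t}$, where we may assume $\kappa>0$. By Lemma \ref{lem-mult} these vectors are orthonormal and $\norm{XE_t}\ge\kappa/2$. Jensen's inequality and Lemma \ref{lem-trace} give
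\[
\abs\cT(\kappa/2)^{2m}\le\sum_{t\in\cT}\langle X^*XE_t,E_t\rangle^m\le\sum_{t\in\cT}\langle(X^*X)^mE_t,E_t\rangle\le(8a)^{2m}.
\]
Hence $\kappa\le16a\abs\cT^{-1/(2m)}$. Since $m^{-1}\log\abs\cT\gg_a(\log Z)^2/(\cL\log p)$, the theorem follows.
\end{proof}

\section{Distribution results}\label{sec-distribution}

We now replace the condition on the Fourier support by near-invariance under translation. Write $\Delta F(x)=F(x+1)-F(x)$, and let $\mu(F)$ be the mean of $F$ on $\F_p$.

\begin{cor}\label{cor-slow}
Let $a,b$ be as in Theorem \ref{thm-general} and let $1\le H\le p$. Suppose that $\norm{\Delta F}\le\norm F/H$ and $\norm{\Delta G}\le\norm G/H$. Then, for some $\delta=\delta(a,b)>0$,
\[
\sum_{u\in\F_p^\times}F(c_1u^a)\overline{G(c_2u^b)}-p\,\mu(F)\overline{\mu(G)}
\ll_{a,b}\exp\Big(-\delta\frac{(\log H)^2}{\cL\log p}\Big)\norm F\norm G .
\]
\end{cor}

\begin{proof}
We may assume that $H$ is large. Put $Z=\sqrt H$, and write $F=\mu(F)+F_1+F_2$, where $F_1\in\cS(Z)$ and $F_2$ has frequencies $p/Z<\abs n\le p/2$. For these frequencies $\abs{e(n/p)-1}\ge4/Z$, so $\norm{F_2}\le Z\norm{\Delta F}\le\norm F/Z$. Decompose $G$ in the same way.

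By \eqref{trivial}, the terms involving $F_2$ or $G_2$ contribute $O(\norm F\norm G/Z)$. Theorem \ref{thm-general} bounds the term with $F_1$ and $G_1$. For $n\not\equiv0\pmod p$ the Gauss sum $\sum_{u\ne0}e(nc_1u^a/p)$ is $O_a(\sqrt p)$. By Cauchy--Schwarz,
\[
\sum_{u\ne0}F_1(c_1u^a)\ll_a\sqrt{p/Z}\,\norm F .
\]
Since $\abs{\mu(G)}\le\norm G/\sqrt p$, the term with $F_1$ and $\mu(G)$ is $O(Z^{-1/2}\norm F\norm G)$. The same holds for the term with $\mu(F)$ and $G_1$. The last term is $(p-1)\mu(F)\overline{\mu(G)}$, which differs from the main term by at most $\norm F\norm G/p$. As $H\le p$, all these errors are acceptable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sets}]
We may assume that $A,B$ are non-empty and $H\ge2$. We have $\norm{\Delta1_A}^2\le2\abs A/H$, and similarly for $B$. Apply Corollary \ref{cor-slow} to $F=1_B$ and $G=1_A$, with $(a,b)=(k,1)$ and with $\sqrt{H/2}$ in place of $H$. The point $x=0$ contributes at most $1\le\sqrt{\abs A\abs B}/H$.
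\end{proof}

\section{Results for Hecke congruence groups}\label{sec-hecke}

\subsection{The two halves of a modular symbol}
For $f\in S_2(\Gamma_0(q))$ let $f^*(z)=q^{-1}z^{-2}f(-1/(qz))$, which lies in the same space. Put $y_0=1/(p\sqrt q)$, and define
\[
A_f(x)=2\pi i\int_{i\infty}^{x/p+iy_0}f(z)\,dz=\sum_{n\ge1}\frac{a_f(n)}n\,e^{-2\pi ny_0}e(nx/p),\qquad x\in\F_p .
\]
The following identity is the usual approximate functional equation.

\begin{lem}\label{lem-split}
For $p\nmid q$ and $x\in\F_p^\times$ we have $\langle x/p\rangle_f=A_f(x)-A_{f^*}(-(qx)^{-1})$.
\end{lem}

\begin{proof}
Choose integers $\alpha,\beta$ with $\alpha p-q\beta x=1$, and let
\[
W=\begin{pmatrix}\alpha&x\\q\beta&p\end{pmatrix}\begin{pmatrix}0&-1\\q&0\end{pmatrix}.
\]
Then $W$ pulls $f(z)\,dz$ back to $f^*(z)\,dz$, and it sends $\beta/p+iy$ to $x/p+i/(qp^2y)$. Therefore
\[
2\pi i\int_{x/p+iy_0}^{x/p}f(z)\,dz=2\pi i\int_{\beta/p+iy_0}^{i\infty}f^*(z)\,dz=-A_{f^*}(\beta).
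\]
Finally, $\beta\equiv-(qx)^{-1}\pmod p$.
\end{proof}

Choose $Z$ by
\begin{equation}\label{Zchoice}
\log Z=C_1\sqrt{\log p}\,\log\log p,
\end{equation}
where $C_1=C_1(a,b)$ is large. Write $A_f=A_f^\flat+A_f^\sharp$, where $A_f^\flat\in\cS(Z)$ consists of the terms with $n\le p/Z$. We apply Parseval's identity to each block $jp<n\le(j+1)p$ and use the bound $\sum_{n\le X}\abs{a_f(n)}^2\ll_fX^2$, see \cite[Theorem 5.1]{Iw}. The blocks with $j\ge1$ have total norm $O_f(\sqrt p)$, because of the exponential factor. Hence
\begin{equation}\label{norms}
\lVert A_f^\flat\rVert^2\ll_fp\log p,\qquad\lVert A_f^\sharp\rVert^2\ll_fp\log Z .
\end{equation}

\subsection{Covariance}

\begin{proof}[Proof of Theorem \ref{thm-symbols}]
By Lemma \ref{lem-split}, the sum over $u$ is a combination of four sums
\[
\sum_{u\in\F_p^\times}\psi(u)A_{f'}(c_1'u^{\pm a})\overline{A_{g'}(c_2'u^{\pm b})},
\]
with $f'\in\{f,f^*\}$, $g'\in\{g,g^*\}$ and $c_1',c_2'\in\F_p^\times$. By Theorem \ref{thm-general}, \eqref{Zchoice} and \eqref{norms}, the pair $A_{f'}^\flat,A_{g'}^\flat$ contributes
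\[
\ll\exp(-\delta C_1^2\log\log p)\,p\log p\ll p .
\]
By \eqref{trivial} and \eqref{norms}, the other three pairs contribute
\[
\ll p\sqrt{\log p\log Z}\ll p(\log p)^{3/4}(\log\log p)^{1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-values}]
By orthogonality of characters, the left-hand side equals
\[
\frac1p\sum_{\substack{x,y\in\F_p^\times\\cx^a=y^b}}\psi(x)\langle x/p\rangle_f\overline{\langle y/p\rangle_g}.
\]
Write $a=da'$ and $b=db'$ with $d=(a,b)$. The solutions form at most $d$ fibres of the homomorphism $(x,y)\mapsto y^{b'}x^{-a'}$. Since $(a',b')=1$, each fibre is parametrized bijectively by $u\mapsto(x_0u^{b'},y_0'u^{a'})$, where $(x_0,y_0')$ is any of its points. Now apply Theorem \ref{thm-symbols} with the exponents $b',a'$ and the character $\psi^{b'}$.
\end{proof}

\subsection{Pairwise independence}
Lemma \ref{lem-split} splits $\langle u^a/p\rangle_f$ and $\langle u^b/p\rangle_g$ into two halves each. Either half of the first symbol is asymptotically independent of either half of the second, as the next result shows when applied to the exponents $\pm a,\pm b$.

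\begin{prop}\label{prop-halves}
Let $f,g,a,b$ be as in Theorem \ref{thm-symbols}, and let $\Phi,\Psi:\C\to\mathbb R$ be bounded Lipschitz functions. For $u$ uniform in $\F_p^\times$, the covariance of
\[
\Phi\Big(\frac{A_f(c_1u^a)}{\sqrt{\log p}}\Big)\quad\text{and}\quad\Psi\Big(\frac{A_g(c_2u^b)}{\sqrt{\log p}}\Big)
\]
is $O\big((\log p)^{-1/4}(\log\log p)^{1/2}\big)$, uniformly in $c_1,c_2\in\F_p^\times$.
\end{prop}

\begin{proof}
By \eqref{norms}, replacing $A_f,A_g$ by $A_f^\flat,A_g^\flat$ changes the covariance by $O(\sqrt{\log Z/\log p})$, which is acceptable. After adding constants we may assume that $\Phi,\Psi\ge1$. Put $F=\Phi(A_f^\flat/\sqrt{\log p})$ and $G=\Psi(A_g^\flat/\sqrt{\log p})$. Then $\norm F\asymp\sqrt p$. Since $\lVert\Delta A_f^\flat\rVert\le2\pi\lVert A_f^\flat\rVert/Z$, we also have $\norm{\Delta F}\ll\norm F/Z$. The same holds for $G$. Apply Corollary \ref{cor-slow}, with $H\asymp Z$, to the pairs $(F,G)$, $(F,1)$ and $(1,G)$. If $C_1$ is large enough, it shows that $F(c_1u^a)$ and $G(c_2u^b)$ have covariance $O(1/\log p)$.
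\end{proof}

\end{document}
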